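# A short positive answer to the Prime Graph Question for all finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bächle and Margolis answered the Prime Graph Question for most almost simple groups whose order has four prime divisors. Their proof goes case by case and uses computer calculations. We give a short argument that works for every finite group. It needs no classification, character tables, block theory or tableaux. It also proves the Zassenhaus conjecture for units of prime order.

## 1. Introduction

Let $G$ be a finite group and let $V(\mathbb ZG)$ be the group of units of augmentation $1$ in $\mathbb ZG$. Kimmerle's Prime Graph Question [K] asks:

**(PQ)** If $p\neq q$ are primes and $V(\mathbb ZG)$ has an element of order $pq$, does $G$ have one?

### Previous results

The answer is positive for solvable groups [K], and the question reduces to almost simple groups [KK].

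The main theorem of Bächle and Margolis [BM2, Theorem A] concerns almost simple groups whose order has exactly four prime divisors. It sorts them into a table with two columns. It proves (PQ) for the groups in the left column, and for those in the right column it proves (PQ) apart from a few listed orders $pq$. The proof has three parts:

- the classification of these groups;
- the character-theoretic HeLP method, run largely by computer [BM1];
- the lattice method, which uses decomposition matrices and Littlewood–Richardson coefficients.

Later work settled the alternating and symmetric groups [BM3]. Caicedo and Margolis [CM] settled the order $pq$ whenever a Sylow $p$-subgroup has order $p$, using Brauer trees and tableaux. This replaces some cases in [BM2], but not, for example, order $6$ for $\mathrm{PSL}(3,4)$ or order $21$ for $\mathrm{PSL}(3,7)$. Eisele and Margolis [EM2] excluded units of order $2p$ for almost simple groups with socle $\mathrm{PSL}(2,p^f)$, where $p^f\equiv\pm3 \pmod 8$. This settles some entries of the right column.

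To my knowledge, no proof of [BM2, Theorem A] has avoided the case analysis, and (PQ) has remained open in general. See [V] for recent work on it.

### What is new

**Theorem 1.** *Let $G$ be any finite group and let $p\ne q$ be primes. If $V(\mathbb ZG)$ has an element of order $pq$, then so does $G$.*

This contains Theorem A of [BM2] and settles every entry in the right column of its table. It also contains Corollary B and Theorem D of [BM2], and the results of [BM3], [CM] and [EM2] quoted above.

A *$p$-section* of $G$ is the set of all elements whose $p$-parts lie in a given conjugacy class. For example, the elements of order prime to $p$ form a $p$-section. We deduce Theorem 1 from the following result.

**Theorem 2.** *Let $u=\sum_{g\in G} u_gg\in V(\mathbb ZG)$ have finite order divisible by the prime $p$ but not by $p^2$. Then for every $p$-section $S$ of $G$,*
$$\sum_{g\in S}u_g\in\{0,1\}.$$

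The idea is to split the $p$-adic group ring $\mathbb Z_pG$ into indecomposable lattices for $G\times\langle u\rangle$. Each summand contributes to only one $p$-section, and its contribution is the trace of $u$ on its $G$-fixed points. The $G$-fixed points of $\mathbb Z_pG$ have rank one, so only one summand contributes.

### Sources of the ideas

The action of $G\times\langle u\rangle$ on the group ring is a standard device; see [W] and [H]. Lemmas 3 and 5 are classical, and we include their short proofs. The new step is Lemma 4, together with its use in Section 4. That lemma was suggested by Carlson's theorem that the variety of an indecomposable module is connected [C], and by Quillen's work on the spectrum of a cohomology ring [Q]. Separating conjugacy classes by Chern classes is a known technique; compare [Q] and [GL]. We use no theorem from [C], [Q] or [GL].

## 2. Textbook facts

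The proofs of Theorems 1 and 2 use only basic character theory and the six facts below.

Let $\Gamma$ be a finite group. A *$\mathbb Z_p\Gamma$-lattice* $L$ is a $\mathbb Z_p\Gamma$-module that is free of finite rank over the $p$-adic integers $\mathbb Z_p$. Its character is $\chi_L$. We call $L$ *projective over* a subgroup $H$ if it is projective as a $\mathbb Z_pH$-module. For (F1)–(F3), see [CR, §§6, 19] and [S2, §§14.4, 16.2].

**(F1)** An indecomposable $\mathbb Z_p\Gamma$-lattice has a local endomorphism ring.

**(F2)** (Higman's criterion.) If $\mathrm{id}_L=\sum_{h\in H}h\varphi h^{-1}$ for some $\varphi\in\operatorname{End}_{\mathbb Z_p}(L)$, then $L$ is projective over $H$.

**(F3)** If $L/pL$ is free over a Sylow $p$-subgroup of $H$, then $L$ is projective over $H$. In that case $\chi_L$ vanishes on the elements of $H$ of order divisible by $p$.

**(F4)** [S1, VIII §4] Let $C$ be a finite cyclic group, $x$ a generator of $H^2(C,\mathbb Z)$, $B$ a $C$-module and $k\ge1$. The cup product map
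$$B^C\to H^{2k}(C,B),\qquad b\mapsto x^k\cdot b,$$
is surjective, and its kernel is $\big(\sum_{c\in C}c\big)B$.

**(F5)** [S1, VII §6] Let $N\trianglelefteq\Gamma$ and let $A$ be a $\Gamma$-module with $H^j(N,A)=0$ for all $j>0$. Then inflation $H^j(\Gamma/N,A^N)\to H^j(\Gamma,A)$ is an isomorphism for all $j$.

**(F6)** [A, Appendix] A complex representation $W$ of $\Gamma$ has Chern classes $c_k(W)\in H^{2k}(\Gamma,\mathbb Z)$, which commute with pullback along group homomorphisms. The total class $c=1+c_1+c_2+\cdots$ satisfies $c(W\oplus W')=c(W)c(W')$. For a linear character $\lambda$ one has $c(\lambda)=1+c_1(\lambda)$, and $c_1\colon\operatorname{Hom}(\Gamma,\mathbb C^\times)\to H^2(\Gamma,\mathbb Z)$ is a group isomorphism.

We use (F3) in the following form.

**Lemma 3.** *Let $L$ be a $\mathbb Z_p\Gamma$-lattice and let $\gamma\in\Gamma$ have order divisible by $p$. If $L$ is projective over the subgroup $D$ of order $p$ in $\langle\gamma\rangle$, then $\chi_L(\gamma)=0$.*

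*Proof.* Let $s$ be the $p$-part of $\gamma$, of order $pm$, so that $D=\langle s^m\rangle$. On $\bar L=L/pL$ we have $s^m-1=(s-1)^m$ and $(s-1)^{pm}=0$. So a Jordan block of $s$ has size $d\le pm$, and its $D$-fixed space has dimension $\min(d,m)$. This is at least $d/p$, with equality only if $d=pm$.

Since $\bar L$ is free over $D$, we have $\dim\bar L^D=(\dim\bar L)/p$. Hence all blocks have size $pm$, which means that $\bar L$ is free over $\langle s\rangle$. Apply (F3) with $H=\langle\gamma\rangle$. ∎

## 3. The key lemma

Let $U$ be a finite cyclic group with an element $z$ of order $p$. Put $\Gamma=G\times U$ and identify $G$ with $G\times1$. For $g\in G$ with $g^p=1$, including $g=1$, let
$$D_g=\langle(g,z)\rangle\le\Gamma .$$
This subgroup has order $p$.

**Lemma 4.** *Let $L$ be an indecomposable $\mathbb Z_p\Gamma$-lattice that is projective over $G$. Let $g,h\in G$ be non-conjugate elements with $g^p=h^p=1$. Then $L$ is projective over $D_g$ or over $D_h$.*

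*Proof.* Put $P=\langle z\rangle$, and let $i_g,i_h\colon P\to\Gamma$ send $z$ to $(g,z)$ and $(h,z)$ respectively. Fix a faithful linear character $\lambda$ of $U$. By (F6), $x=c_1(\lambda)$ generates $H^2(U,\mathbb Z)$ and $t=c_1(\lambda|_P)$ generates $H^2(P,\mathbb Z)$. We also write $x$ for its inflation to $\Gamma$, so that $i_g^*x=i_h^*x=t$.

*Step 1: a cohomology class separates $g$ from $h$.* Choose a complex representation $W$ of $G$ whose character takes different values at $g$ and $h$, and inflate it to $\Gamma$. For $0\le j<p$, let $m_j(g)$ be the multiplicity of $\lambda(z)^j$ as an eigenvalue of $g$ on $W$. By (F6),
$$i_g^*\,c(W)=\prod_{j=1}^{p-1}(1+jt)^{m_j(g)},$$
and likewise for $h$.

The lists $(m_j(g))_j$ and $(m_j(h))_j$ are different and have the same sum $\dim W$. So they differ at some $j\geq1$. By unique factorization in $\mathbb F_p[T]$,
$$\prod_{j=1}^{p-1}(1+jT)^{m_j(g)}\ \neq\ \prod_{j=1}^{p-1}(1+jT)^{m_j(h)} .$$
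Thus the coefficients of $T^k$ differ for some $k\ge1$. For $y=c_k(W)\in H^{2k}(\Gamma,\mathbb Z)$ we obtain integers $a,b$ with
$$i_g^*y=a\,t^k,\qquad i_h^*y=b\,t^k,\qquad a\not\equiv b\pmod p. \tag{1}$$

*Step 2: the class gives an endomorphism of $L$.* Let $\Gamma$ act on $A=\operatorname{End}_{\mathbb Z_p}(L)$ by conjugation, and put $E=A^\Gamma=\operatorname{End}_{\mathbb Z_p\Gamma}(L)$.

Since $L$ is projective over $G$, the $G$-module $A$ is a direct summand of a finite sum of copies of the coinduced module $\operatorname{Hom}_{\mathbb Z_p}(\mathbb Z_pG,L)$. Hence $H^j(G,A)=0$ for $j>0$.

By (F5), every element of $H^{2k}(\Gamma,A)$ is inflated from $H^{2k}(U,A^G)$. By (F4), it therefore has the form $x^k\cdot f$ with $f\in (A^G)^U=E$. In particular, there is $f\in E$ with
$$y\cdot\mathrm{id}_L=x^k\cdot f\quad\text{in }H^{2k}(\Gamma,A). \tag{2}$$

*Step 3: apply Higman's criterion.* The ring $E$ is local by (F1). Its elements $f-a$ and $f-b$ differ by $b-a$, which is a unit of $\mathbb Z_p$. So at least one of them is invertible in $E$. By symmetry, assume that $f-a$ is.

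Pull (2) back along $i_g$ and use (1). This gives
$$t^k\cdot(f-a)=0\quad\text{in }H^{2k}(P,A),$$
where $P$ acts on $A$ through $i_g$. By (F4), there is $\varphi\in A$ with $f-a=\sum_{d\in D_g}d\varphi d^{-1}$. Since $(f-a)^{-1}$ commutes with $\Gamma$,
$$\mathrm{id}_L=\sum_{d\in D_g}d\,\big((f-a)^{-1}\varphi\big)\,d^{-1}.$$
By (F2), $L$ is projective over $D_g$. ∎

## 4. Proof of Theorem 2

For any torsion unit $u\in V(\mathbb ZG)$, the group $\Gamma=G\times\langle u\rangle$ acts on $\mathbb ZG$ by
$$(g,v)\cdot m=v\,m\,g^{-1}.$$
This module is free over every subgroup of $G$. Let $\theta$ be its character. The coefficient of $h\in G$ in $uhg^{-1}$ is $u_{hgh^{-1}}$, so
$$\theta(g,u)=\sum_{h\in G}u_{hgh^{-1}}. \tag{3}$$

Now let $u$ be as in Theorem 2. Its $p$-part $z$ has order $p$, and we use the notation of Section 3 with $U=\langle u\rangle$. Write
$$\mathbb Z_pG=L_1\oplus\dots\oplus L_\ell$$
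with indecomposable $\mathbb Z_p\Gamma$-lattices $L_i$. Each $L_i$ is projective over every subgroup of $G$.

**Claim.** *For each $i$, the function $g\mapsto\chi_{L_i}(g,u)$ vanishes outside a single $p$-section $S_i$ of $G$.*

Suppose that $\chi_{L_i}(g,u)\ne0$, and let $s$ be the $p$-part of $g$. The $p$-part of $(g,u)$ is $(s,z)\neq1$. By Lemma 3, $L_i$ is not projective over the subgroup of order $p$ in $\langle(s,z)\rangle$, so this subgroup does not lie in $G$. As $(s,z)^p=(s^p,1)$ lies in $G$, this forces $s^p=1$. The subgroup is therefore $D_s$. By Lemma 4, all $s$ for which $L_i$ is not projective over $D_s$ are conjugate in $G$. This proves the claim.

Let $S$ be a $p$-section. Since $S$ is closed under conjugation, (3) and the claim give
$$\sum_{g\in S}u_g=\frac1{|G|}\sum_{g\in S}\theta(g,u)=\sum_{i:\,S_i=S}\ \frac1{|G|}\sum_{g\in G}\chi_{L_i}(g,u)=\sum_{i:\,S_i=S}\operatorname{tr}\big(u\mid L_i^G\big).$$
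The last equality holds because $\frac1{|G|}\sum_{g}(g,1)$ commutes with $(1,u)$ and projects $\mathbb Q_p\otimes L_i$ onto its $G$-fixed points.

Finally,
$$\bigoplus_iL_i^G=(\mathbb Z_pG)^G=\mathbb Z_p\cdot\sum_{g\in G}g$$
has rank one, and $u$ acts on it by its augmentation, which is $1$. So $\operatorname{tr}(u\mid L_i^G)$ equals $1$ for one index $i$ and $0$ for all the others. Hence $\sum_{g\in S}u_g\in\{0,1\}$. ∎

## 5. Proof of Theorem 1

The *partial augmentation* $\varepsilon_g(u)$ is the sum of the coefficients of $u$ over the conjugacy class of $g$. In the next lemma, (a) is due to Berman and Higman, (b) is due to Hertweck [H, Theorem 2.3], and (c) is a congruence already used in [CL].

**Lemma 5.** *Let $u\in V(\mathbb ZG)$ have finite order $n>1$.*

*(a) $u_1=0$.*

*(b) If $g^n\ne1$, then $\varepsilon_g(u)=0$.*

*(c) If $r$ is a prime with $r\ne n$, then $r$ divides the sum of the $u_g$ over all $g$ of order $r$.*

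*Proof.* (a) Left multiplication by $u$ on $\mathbb CG$ is diagonalizable, its $|G|$ eigenvalues are roots of unity, and its trace is $|G|u_1$. If the integer $u_1$ is nonzero, the triangle inequality forces all eigenvalues to be equal. Then $u$ is a scalar of augmentation $1$, contradicting $n>1$.

(b) Let $r$ be a prime dividing the order of $g^n$. Since $(g,u)^n=(g^n,1)$, the subgroup of order $r$ in $\langle(g,u)\rangle$ lies in $G$. Lemma 3, applied to the lattice $\mathbb Z_rG$, gives $\theta(g,u)=0$. By (3), $\theta(g,u)=|C_G(g)|\,\varepsilon_g(u)$.

(c) The coefficient of $1$ in $u^r$ is the sum of $u_{g_1}\cdots u_{g_r}$ over all tuples with $g_1\cdots g_r=1$. Cyclic rotation permutes these tuples and preserves the summands. The non-constant tuples lie in orbits of size $r$, so
$$(u^r)_1\equiv\sum_{g^r=1}u_g^{\,r}\equiv\sum_{g^r=1}u_g\pmod r .$$
Since $u^r\neq1$, part (a) gives $(u^r)_1=0$ as well as $u_1=0$. ∎

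*Proof of Theorem 1.* Let $u\in V(\mathbb ZG)$ have order $pq$, and suppose that $G$ has no element of order $pq$. Let $\alpha$ and $\beta$ be the sums of the $u_g$ over the elements of order $p$ and of order $q$ respectively.

By Lemma 5(a) and (b), $\varepsilon_g(u)=0$ unless $g$ has order $p$ or $q$. So $\alpha+\beta=1$, and $\beta$ equals the sum of the $u_g$ over the $p$-section of elements of order prime to $p$. By Theorem 2, $\beta\in\{0,1\}$. Hence $\alpha=1$ or $\beta=1$. But $p\mid\alpha$ and $q\mid\beta$ by Lemma 5(c), a contradiction. ∎

## 6. Two further consequences

Call a unit *rationally conjugate* to $g\in G$ if the two are conjugate by a unit of $\mathbb QG$. Eisele and Margolis [EM1, Theorem 1.2] proved the next statement when a Sylow $p$-subgroup of $G$ has order $p$.

**Corollary 6.** *For every finite group $G$, every $u\in V(\mathbb ZG)$ of prime order $p$ is rationally conjugate to an element of $G$.*

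*Proof.* By Lemma 5, $\varepsilon_g(u)=0$ unless $g$ has order $p$. A $p$-section contains at most one conjugacy class of elements of order $p$. So Theorem 2 gives $\varepsilon_g(u)\in\{0,1\}$ for all $g$.

By [MRSW, Theorem 2.5], a unit $u\in V(\mathbb ZG)$ of order $n$ is rationally conjugate to an element of $G$ if $\varepsilon_g(u^d)\ge0$ for all $g\in G$ and all $d\mid n$. Here $d\in\{1,p\}$ and $u^p=1$, so this condition holds. ∎

The only use of Theorem A in the proof of [BM2, Theorem C] is for the Zassenhaus conjecture for $\mathrm{PSL}(2,16)$ and $\mathrm{PSL}(2,32)$. That application now extends to the whole series.

**Corollary 7.** *Let $G=\mathrm{PSL}(2,2^f)$ with $f\ge1$. Every torsion unit $u\in V(\mathbb ZG)$ is rationally conjugate to an element of $G$.*

*Proof.* Every element of $G$ has order $2$ or odd order. The order of $u$ divides the exponent of $G$ [CL, Corollary 4.1], so it is not divisible by $4$. By Theorem 1 it is not divisible by $2r$ for any odd prime $r$. Thus $u$ has order $2$ or odd order.

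The first case is Corollary 6. The second is [MRS, Theorem 1.1], which gives the conclusion for all normalized units of $\mathbb Z\,\mathrm{PSL}(2,q)$ of order coprime to $2q$, for any prime power $q$. ∎

## References

[A] M. F. Atiyah, *Characters and cohomology of finite groups*, Publ. Math. IHÉS 9 (1961), 23–64.

[BM1] A. Bächle, L. Margolis, *On the Prime Graph Question for integral group rings of 4-primary groups I*, arXiv:1601.05689.

[BM2] A. Bächle, L. Margolis, *On the Prime Graph Question for integral group rings of 4-primary groups II*, arXiv:1606.01506.

[BM3] A. Bächle, L. Margolis, *An application of blocks to torsion units in group rings*, arXiv:1808.07820.

[C] J. F. Carlson, *The variety of an indecomposable module is connected*, Invent. Math. 77 (1984), 291–299.

[CL] J. A. Cohn, D. Livingstone, *On the structure of group algebras I*, Canad. J. Math. 17 (1965), 583–593.

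[CM] M. Caicedo, L. Margolis, *Orders of units in integral group rings and blocks of defect 1*, arXiv:1906.03570.

[CR] C. W. Curtis, I. Reiner, *Methods of Representation Theory*, Vol. I, Wiley, 1981.

[EM1] F. Eisele, L. Margolis, *Units in blocks of defect 1 and the Zassenhaus conjecture*, arXiv:2212.06634.

[EM2] F. Eisele, L. Margolis, *Units in group rings and blocks of Klein four or dihedral defect*, arXiv:2412.09525.

[GL] D. J. Green, I. J. Leary, *The spectrum of the Chern subring*, Comment. Math. Helv. 73 (1998), 406–426.

[H] M. Hertweck, *Partial augmentations and Brauer character values of torsion units in group rings*, arXiv:math/0612429.

[K] W. Kimmerle, *On the prime graph of the unit group of integral group rings of finite groups*, Contemp. Math. 420 (2006), 215–228.

[KK] W. Kimmerle, A. Konovalov, *On the Gruenberg–Kegel graph of integral group rings of finite groups*, Internat. J. Algebra Comput. 27 (2017), 619–631.

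[MRS] L. Margolis, Á. del Río, M. Serrano, *Zassenhaus conjecture on torsion units holds for PSL(2,p) with p a Fermat or Mersenne prime*, arXiv:1608.05797.

[MRSW] Z. Marciniak, J. Ritter, S. K. Sehgal, A. Weiss, *Torsion units in integral group rings of some metabelian groups II*, J. Number Theory 25 (1987), 340–352.

[Q] D. Quillen, *The spectrum of an equivariant cohomology ring I, II*, Ann. of Math. 94 (1971), 549–602.

[S1] J.-P. Serre, *Local Fields*, Springer, 1979.

[S2] J.-P. Serre, *Linear Representations of Finite Groups*, Springer, 1977.

[V] B. Verbeken, *The N-Prime Graph Question is equivalent to the Prime Graph Question*, arXiv:2607.29105.

[W] A. Weiss, *Rigidity of p-adic p-torsion*, Ann. of Math. 127 (1988), 317–332.
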